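\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\ #3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Modular forms, Fredholm determinants and congruences of quadratic order}
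\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F33, 11F30, 14F30}

\begin{abstract}
The Atkin and Swinnerton-Dyer congruences for forms of weight $k$, as proved by Scholl and extended by Kazalicki--Scholl and Allen--Long--Saad, have modulus $p^{(k-1)s+O(1)}$. We show that they are the linear part of congruences with modulus $p^{cs^2}$, in which an entire power series replaces the Frobenius polynomial. Such congruences hold for meromorphic forms of any rational weight on any subgroup of finite index, at every prime where the coefficients are bounded. At good primes we give the series and the constant $c$ explicitly, and we prove that neither the quadratic growth nor the constant can be improved in general. As an application we obtain a short $p$-adic proof of the unbounded denominators theorem, in a form that uses only a thin set of coefficients.
\end{abstract}

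\maketitle

\section{Introduction}

Atkin and Swinnerton-Dyer \cite{ASD} found that the Hecke relations, which fail on noncongruence subgroups, survive there as congruences. Scholl \cite{Sch} proved such congruences for cusp forms, and Kazalicki and Scholl \cite{KS} for forms with poles at the cusps. The theorem of \cite[\S2]{KS} concerns a weakly exact form $f=\sum a(n)q^{n/m}$ of weight $k\ge2$ whose de Rham class is killed by $H(\phi_p)$, where $H=\sum A_iT^i$ has $p$-integral coefficients and $\phi_p$ is the Frobenius at a good prime. Apart from roots of unity, which we restore in \S\ref{sec:summary}, it says that
\begin{equation}\label{eq:KS}
\sum_i p^{(k-1)i}A_i\,a(n/p^i)\equiv0\pmod{p^{(k-1)s}}\qquad\text{if }p^s\mid n.
\end{equation}
Allen, Long and Saad \cite{ALS}, and for congruence subgroups Bordignon \cite{Bor}, have since allowed poles in the upper half-plane; see also the conjectures of Zhang \cite{Zh}. In these results $p$ is good, $k\ge 2$ is an integer, and the exponent of the modulus is linear in $s$.

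Here we make the exponent quadratic, and remove the conditions on the prime, the weight and the poles, asking only that the coefficients be $p$-adically bounded. The polynomial is replaced by a power series, although each congruence still has finitely many terms. Take for instance $E_4^6/\Delta-1464E_4^3=\sum a(n)q^n$, for which \cite{KS} gives a three-term congruence modulo $p^{11s}$ when $p\ge11$. We construct $C\in1+T\Z_p[[T]]$, with algebraic coefficients, such that $(1-\tau(p)T+p^{11}T^2)\,C(p^{11}T)=\sum B_iT^i$ satisfies
\[
\sum_iB_i\,a(np^{1-i})\equiv0\pmod{p^{\max\{11s,\ 6s^2/(p+1)-O(s)\}}}\qquad\text{if }p^s\mid n.
\]
Division by $C(p^{11}T)$ gives back the three-term congruence. We also exhibit forms for which no polynomial does better than a linear exponent, and no power series does better than a quadratic one.

In the last part of the paper we compare the new congruences with the archimedean size of the coefficients. This gives a new proof of the theorem of Calegari, Dimitrov and Tang \cite{CDT} that noncongruence forms have unbounded denominators. The proof uses no holonomy bounds or Nevanlinna theory, and it finds the denominators on a set of indices with counting function $O(x^{3/4})$.

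The method is to work with the whole space of overconvergent forms, and not with its finite-dimensional de Rham quotient. For congruence subgroups this goes back to Dwork and Katz \cite[Ch.~3]{Ka}. Congruences of any linear order then follow from the asymptotic expansions of Gouv\^ea and Mazur \cite{GM}, and our constant is that of Wan's bound for the Newton polygon \cite{W1}. So for weakly modular forms on congruence subgroups, Theorem~\ref{thm:good} is close to a restatement of known facts. Supersingular poles are treated by overconvergence in \cite{BGKMR}, and ordinary residue discs are removed in \cite{Bor}. The determinant argument of \S\ref{sec:den} is modelled on Dwork's rationality criterion \cite{Dw}, and Li and Long \cite{LL} had already used Scholl's congruences to study denominators when the space of cusp forms has dimension one. The use of the congruence subgroup property of $\SL_2(\Z[1/p])$ in this subject is due to Serre (see \cite{Th,Ber}), and is also a step in \cite{CDT}.

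\section{Summary of results}\label{sec:summary}

Fix a prime $p$ and an isomorphism $\C\cong\C_p$, and write $v=\ord_p$. A \emph{meromorphic form} of weight $k\in\Q$ is the product of $\eta^{2k}$ and a modular function, meromorphic on $\mathfrak H$ and at the cusps, on a subgroup of finite index in $\SL_2(\Z)$. For $k\in\Z$ this is the usual notion. Let $f=\sum a(n)q^{n/m}$ be such a form, and put
\[
Vf=\sum\zeta^na(n)q^{np/m},\qquad Uf=\sum\zeta^{-n}a(np)q^{n/m}.
\]
Here $\zeta=1$, except that in statements about good primes $\zeta$ is the $m$-th root of unity specified below. For $B=\sum B_iT^i\in\C_p[[T]]$, let $e_s(B,f)$ be the infimum of the valuations of the coefficients of $q^{n/m}$ in $B(V)f$, over all $n\ne0$ divisible by $p^s$. When $\zeta=1$, it is the best exponent in
\[
\sum_iB_i\,a(n/p^i)\equiv0\pmod{p^{e_s(B,f)}}\qquad(p^s\mid n,\ n\neq0).
\]
For $p\nmid n$ put $R_n(T)=\sum_sa_n(U^sf)T^s$, where $a_n$ extracts the coefficient of $q^{n/m}$. Since $UV=1$,
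\begin{equation}\label{eq:R}
e_s(B,f)=\inf\bigl\{v\bigl([T^l]\,BR_n\bigr):l\ge s,\ p\nmid n\bigr\}.
\end{equation}
Implied constants are independent of $s$ and $n$, and $O(s)$ means $O(s+1)$.

\begin{thm}\label{thm:all}
Let $p$ be any prime, and let $f$ be a meromorphic form of rational weight whose coefficients lie in a bounded subset of a finite extension of $\Q_p$. There are $c>0$ and an entire series $D=\sum D_sT^s\in1+T\Z_p[[T]]$ such that
\[
e_s(D,f)\ge cs^2-O(s)\quad\text{and}\quad v(D_s)\ge cs^2-O(s).
\]
\end{thm}

Boundedness is necessary, by \eqref{eq:R} and the invertibility of $D$ in $\Z_p[[T]]$.

\medskip\noindent\emph{Good primes.}
Let $\Gamma\subset\SL_2(\Z)$ have finite index, and let $\mu$ be the index of its image in $\mathrm{PSL}_2(\Z)$. For $N\ge3$ prime to $p$, let $X'/\Z_p$ be the compactified moduli scheme of elliptic curves with a $\boldsymbol\mu_N\times\Z/N$-structure of determinant one. We call $p$ \emph{good} if the following hold for some such $N$.
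\begin{itemize}
\item The modular curve of $\Gamma\cap\Gamma(N)$ has a smooth projective model $X/\Z_p$ on which the cusp $\infty$ is rational.
\item The natural map extends to a finite morphism $\pi\colon X\to X'$, which is \'etale on the complements $Y\to Y'$ of the cusps.
\item The action of $G=\Gamma/(\Gamma\cap\Gamma(N))$ comes from an \'etale subgroup scheme of $\SL(\boldsymbol\mu_N\times\Z/N)$ acting on $X$ compatibly with $\pi$.
\end{itemize}
This is the setting of the proofs in \cite{Sch,KS}, but we allow $p=2,3$ and assume no relation between $p$ and $k$. The cusp widths of $X$ are prime to $p$, by Abhyankar's lemma. Choose a parameter $t$ along $\infty$ with $\delta t^m=q$, $\delta\in\Z_p^*$, and let $\gamma_p\in1+p\Z_p$ satisfy $\gamma_p^m=\delta^{p-1}$. We choose $\zeta$ so that $Vt=\gamma_pt^p$. The precise meaning of \eqref{eq:KS} is then $e_s(H(p^{k-1}T),f)\ge(k-1)s$.

Let $F$ be the Frobenius of $X_{\F_p}$. Let $\Sigma\subset Y(\overline\F_p)$ be a finite, possibly empty, set of ordinary points stable under $F$ and $G$. Put
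\[
\nu=\frac{\#\Sigma}{\deg(X\to X/G)},\qquad \kappa=\frac{\mu(p+1)}{12}+\nu .
\]
Let $I_n$ be the set of pairs $(\gamma,x)$, with $\gamma\in G$ and $x\notin\Sigma$ an ordinary point of $Y(\overline\F_p)$, such that $\gamma F^nx=x$. For such a pair, $\gamma F^n$ gives an endomorphism of degree $p^n$ of the elliptic curve at $x$. Let $\alpha=\alpha(\gamma,x)$ be its unit root, and define
\begin{equation}\label{eq:D}
D^{(k)}(T)=\exp\Bigl(\sum_{n\ge1}\frac{T^n}{n\,\#G}\sum_{I_n}\frac{\alpha^k}{\alpha^2-p^n}\Bigr).
\end{equation}
The coefficients of this series are algebraic numbers.

\begin{thm}\label{thm:good}
Let $p$ be good and $k\in\Z$. Let $f$ be a meromorphic form of weight $k$ on $\Gamma$, each of whose poles in $\mathfrak H$ reduces to a supersingular point or to a point of $\Sigma$. Then the conclusion of Theorem~\ref{thm:all} holds with $D=D^{(k)}$ and $c=1/(2\kappa)$. In particular
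\[
e_s(D^{(k)},f)\ge\frac{s^2}{2\kappa}-O(s).
\]
\end{thm}

\noindent\emph{Linear congruences.}
For $h\ge0$ write $D=D_{<h}D_{\ge h}$, according to whether the reciprocal roots have valuation $<h$ or $\ge h$. The first factor is a polynomial.

\begin{cor}\label{cor:lin}
Let $f,D,c$ be as in either theorem.

\textup{(i)} For every $h\ge0$ we have $e_s(D_{<h},f)\ge hs-O(1)$. Moreover $\deg D_{<h}\le h/c+O(1)$, uniformly in $h$.

\textup{(ii)} Let $B$ be a polynomial with $e_s(B,f)\ge hs+b$ for all $s\ge0$. Then
\[
e_s(BD_{\ge h},f)\ge\max\{hs+b,\ cs^2-O(s)\}.
\]
\end{cor}

\begin{proof}
The $i$-th coefficients of $D_{\ge h}$ and of its inverse have valuation at least $hi$. By \eqref{eq:R}, multiplication by either series preserves an estimate of the form $e_s\ge hs+b$. This gives the first assertion of (i) and the linear bound in (ii). If $r=\deg D_{<h}$, then $cr^2-O(r)\le v(D_r)\le hr$, which bounds $r$.

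The series $BD_{\ge h}R_n$ converges for $|T|<p^h$, and its product with $D_{<h}$ satisfies the quadratic estimate, uniformly in $n$. We remove the factors $1-\lambda T$ of $D_{<h}$ one at a time. If $\sum y_sT^s$ converges at $1/\lambda$ and $(1-\lambda T)\sum y_sT^s=\sum y_s'T^s$, then $y_s=-\sum_{i\ge1}\lambda^{-i}y'_{s+i}$. So the quadratic estimate passes from $y'_s$ to $y_s$.
\end{proof}

Part (ii) applies in particular to the congruences of \cite{Sch,KS}. Taking $h=k-1$, $\Sigma=\emptyset$ and $C(p^{k-1}T)=D^{(k)}_{\ge k-1}(T)$, we obtain the following. The algebraicity of $C$ is checked in \S\ref{sec:trace}.

\begin{cor}\label{cor:KS}
Let $p$ be good and $k\ge2$. There is an entire series $C\in1+T\Z_p[[T]]$ with algebraic coefficients, independent of $f$ and $H$, such that \eqref{eq:KS} holds for $n\neq0$ with $HC$ in place of $H$, and with the exponent $(k-1)s$ replaced by
\[
\max\Bigl\{(k-1)s,\ \frac{6s^2}{\mu(p+1)}-O(s)\Bigr\}.
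\]
\end{cor}

Multiplying by $C^{-1}$, one recovers \eqref{eq:KS}.

\medskip\noindent\emph{Limits to the congruences.}

\begin{thm}\label{thm:sharp}
Let $B\in1+T\C_p[[T]]$ be arbitrary.

\textup{(i)} Let $p$ be good, and let $f$ be a meromorphic form of integer weight on $\Gamma$ with exactly one pole in $\Gamma\backslash\mathfrak H$. Suppose that the pole is simple, and that its elliptic curve has no complex multiplication and has ordinary reduction with $j\not\equiv0,1728$. Take $\Sigma$ minimal. Then
\[
e_s(B,f)\le\frac{s^2}{2\nu}+O(s).
\]
If $B$ is a polynomial of degree $r$, then $e_s(B,f)\le\lfloor r/\nu\rfloor s+O(1)$.

\textup{(ii)} Let $p=2$, $\Gamma=\SL_2(\Z)$ and $f=j$, so that $1/(2\kappa)=2$. If $e_s(B,j)\ge cs^2$ for all large $s$, then $c\le2$.
\end{thm}

In (i), $\nu$ is the degree over $\F_p$ of the reduction of the pole on $X/G$. So for each $\Gamma$, $p$ and $k$, the constant $1/(2\kappa)$ is asymptotically optimal as $\nu\to\infty$, and by (ii) it is sometimes exactly optimal. We do not determine the best exponent for each individual form. For a general noncongruence form we prove only that no finite congruence is an identity.

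\begin{thm}\label{thm:indep}
Suppose that $p\nmid m$ and that $\Gamma$ contains every $\SL_2(\Z)$-conjugate of $\sm1m01$. Let $f$ be a meromorphic form of integer weight on $\Gamma$ which is not modular for any congruence subgroup. Then $f,Uf,U^2f,\dots$ are linearly independent.
\end{thm}

\begin{thm}\label{thm:den}
Let $f$ be a holomorphic form of integer weight with algebraic coefficients $a(n)$, which is not modular for any congruence subgroup. Let $d_p(x)$ be the least common denominator of the $a(n)$ with
\[
1\le n\le x,\qquad n\le p^{4\ord_p(n)}.
\]
For all but finitely many $p$, we have $\log d_p(x)/\log x\to\infty$ as $x\to\infty$.
\end{thm}

\section{First examples}

Every prime is good for $\SL_2(\Z)$. So each weakly modular form of level one, of any weight, satisfies congruences with exponent $6s^2/(p+1)-O(s)$. The example in the introduction is Corollary~\ref{cor:KS} for $k=12$.

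For the Fermat group $\Phi_0(3)$ of \cite{KS} we have $\mu=18$, and the primes $p>3$ are good. The two forms of weight $3$ in \cite[\S3]{KS} satisfy congruences with exponent $2s+O(1)$. Corollary~\ref{cor:lin} raises this to $s^2/(3p+3)-O(s)$.

Finally take Zhang's form $E_4/(j-j_0)$ \cite{Zh}, where $j_0\in\Z_p$ is as in Theorem~\ref{thm:sharp}(i). Here $\nu=1$, and the best exponent attainable lies between
\[
\frac{6s^2}{p+13}-O(s)\quad\text{and}\quad\frac{s^2}2+O(s).
\]
No recurrence with four terms has exponent larger than $3s+O(1)$. Thus the rate $k-1$ in the four-term congruences of \cite{ALS,Zh} cannot be improved without lengthening them.

\section{Review of Fredholm theory}\label{sec:fred}

We need a quantitative form of the estimates of \cite{Se1}. Banach spaces and rigid spaces are taken over $\C_p$.

\begin{prop}\label{prop:fred}
Let $u$ be an operator of norm at most $p^{c_0}$, $c_0\ge0$, on a Banach space $\cB$ of countable type. Suppose that for each $h\ge0$ there is a subspace $L_h$ of dimension at most $\kappa h+c_0$ such that
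\[
\operatorname{dist}(ug,L_h)\le p^{c_0-h}\|g\|\qquad(g\in\cB).
\]
Write $\det(1-Tu)=\sum D_sT^s$ and $\Phi_s=\sum_{i\le s}D_iu^{s-i}$. Then
\[
\max\{|D_s|,\|\Phi_s\|\}\le p^{-s^2/(2\kappa)+O(s)},
\]
where the implied constant depends only on $c_0$ and a positive lower bound for $\kappa$.
\end{prop}

\begin{proof}
The operator $u$ is compact. Changing the norm by a factor at most $p$, and increasing $c_0$, we may assume that $\cB$ has an orthonormal basis. Take an $s\times s$ submatrix of $u$, and let $d_1\le\dots\le d_s$ be the valuations of its elementary divisors. It agrees with a matrix of rank at most $\kappa h+c_0$ up to entries of valuation at least $h-c_0$. Hence $d_i\ge h-c_0$ whenever $i>\kappa h+c_0$, and so $d_i\ge(i-c_0)/\kappa-c_0$ for all $i$. Every $s\times s$ minor therefore has valuation at least $s^2/(2\kappa)-O(s)$. Now $\sum\Phi_sT^s$ is the adjugate of $1-Tu$. So $D_s$ and the entries of $\Phi_s$ are convergent sums of such minors, with signs \cite[\S\S5--6]{Se1}.
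\end{proof}

We apply this as follows. Suppose that $\cB$ embeds continuously in the space of bounded series $\sum_{n\in\Z}b(n)q^{n/m}$, and that $u$ is induced by $U$. The eigenvalues of $u$ are then integral, so $D\in1+T\Z_p[[T]]$ provided $(\cB,u)$ descends to $\Q_p$. If $f$ is bounded and $U^{s_0}f\in\cB$, then
\[
D(T)\sum_{s\ge0}U^sf\,T^s=D(T)\sum_{s<s_0}U^sf\,T^s+\sum_{s\ge0}\Phi_s(U^{s_0}f)\,T^{s+s_0},
\]
and \eqref{eq:R} gives
\begin{equation}\label{eq:quad}
e_s(D,f)\ge s^2/(2\kappa)-O(s).
\end{equation}

The subspaces $L_h$ will come from the next lemma. Let $X$ be any smooth projective connected curve over $\cO_{\C_p}$, and $\cL$ a line bundle with $H^1(X,\cL)=0$. Let $S$ be a finite nonempty set of points of the special fibre, with a parameter $z_x$ on the residue disc of each $x\in S$. For a family $\rho=(\rho_x)$ of positive rationals, let $X[\rho]$ be the affinoid obtained by deleting the discs $v(z_x)>\rho_x$. Sections of $\cL$ carry the supremum norm.

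\begin{lem}\label{lem:approx}
Let $\rho_x<\rho'_x$ for all $x$. Let $\fd$ be an effective divisor consisting of $n_x$ points in each disc $v(z_x)>\rho_x'$, where $n_x(\rho'_x-\rho_x)\ge h$. If $g$ is a section of $\cL$ on $X[\rho']$ of norm at most $1$, then on $X[\rho]$ it lies within $p^{-h}$ of an element of $H^0(X_{\C_p},\cL(\fd))$.
\end{lem}

\begin{proof}
Trivialise $\cL$ integrally on each disc. As $H^1(X,\cL)=0$, there is an integral section $\phi_{x,i}$ whose only pole is along $z_x=0$, with principal part $z_x^{-i}$. Its norm on $X[\rho]$ is at most $p^{i\rho_x}$, and likewise for $\rho'$.

Let $P_x(z_x)$ be the monic polynomial of degree $n_x$ defining $\fd$ in the disc of $x$. On the annulus $0<v(z_x)\le\rho'_x$ write $P_xg=g_x^++g_x^-$, separating the nonnegative and negative powers of $z_x$. Since $|P_x|=|z_x|^{n_x}$ there,
\[
g_x^-/P_x=\sum_{i>n_x}c_{x,i}z_x^{-i},
\]
where $|c_{x,i}|p^{i\rho'_x}$ is at most $1$ and tends to $0$. So $g_1=\sum c_{x,i}\phi_{x,i}$ converges on $X[\rho']$, and has norm at most $p^{-h}$ on $X[\rho]$. On each annulus, $g-g_1$ differs from $g_x^+/P_x$ by a function holomorphic on the whole disc. Hence $g-g_1$ extends to a global section of $\cL(\fd)$, which is algebraic by GAGA.
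\end{proof}

\section{Bounded $q$-expansions and Frobenius}

We prove Theorem~\ref{thm:all}. The $q$-expansion itself will provide a curve with good reduction and a lift of Frobenius.

Replacing $\tau$ by $m\tau$, we obtain a nonzero series $f\in\C_p((q))$ with the following property: for some $M\ge1$ with $Mk\in\Z$, the series $f^{12M}/\Delta^{Mk}$ is algebraic over $\C_p(j)$. The quotient of two series with this property is algebraic over $\C_p(j)$. Such series therefore form a vector space, which is stable under conjugation of the coefficients. So the components of $f$, with respect to a $\Q_p$-basis of its coefficient field, also have the property.

Let $\Lambda$ be the $p$-adic completion of $\Z_p((q))$, a discrete valuation ring with residue field $\F_p((q))$. Scale one nonzero component to a unit $f_0$ of $\Lambda$. Then $f=f_0\sum\beta_ig_i$ with $\beta_i\in\C_p$ and $g_i\in\Lambda$. The elements
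\[
g_i,\qquad \epsilon=f_0/Vf_0,\qquad Vj
\]
of $\Lambda$ are algebraic over $\Q_p(j)$, since $Vj$ and $V\Delta/\Delta$ are modular functions. They generate a finite extension $L$ of $\Q_p(j)$.

The valuation of $\Lambda$ induces on $L$ an extension of the Gauss valuation. It is unramified, because $p$ is a uniformiser and $\F_p((q))=\F_p((1/j))$ is separable over $\F_p(j)$. Invert a suitable element in the integral closure of $\Z_p[j]$ in $L$. This gives an \'etale $\Z_p[j]$-algebra $A\subset\Lambda$ which contains the elements above and satisfies $A\cap p\Lambda=pA$.

Let $A^\dagger\subset\hat A\subset\Lambda$ be its weak completion and its completion. We use the standard facts on weak completions in \cite[\S2]{vdP}. Since $Vj\equiv j^p\pmod p$ and $A$ is \'etale over $\Z_p[j]$, there is a lift of Frobenius to $A^\dagger$ sending $j$ to $Vj$. It agrees with $V$, as there is only one such lift $A\to\Lambda$. Thus $V$ preserves $A^\dagger$.

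The curve $\operatorname{Spec}A/pA$ is smooth and geometrically connected. Let $X/\Z_p$ be a smooth projective lift of its compactification, let $S$ be the set of added points, and let $\tilde S$ be a divisor, \'etale over $\Z_p$, lifting $S$. Write $X_r=X[(r,\dots,r)]$, using parameters along $\tilde S$. By uniqueness of smooth weakly complete lifts, $A^\dagger[1/p]$ is the ring of functions over $\Q_p$ that converge on some $X_r$, $r>0$.

For large $l$, choose a finite map $y\colon X\to\mathbb P^1_{\Z_p}$ with polar divisor $l\tilde S$. Then $X_r=\{v(y)\ge-lr\}$. For small $r_0$, the endomorphism $V$ comes from a morphism $\varphi$ defined on $X_{r_0}$, on which $|\varphi^*y-y^p|<1$. Hence $\varphi^{-1}(X_{pr})=X_r$ for $r<r_0$. This set is relatively compact in $X_{r_0}$, so $\varphi\colon X_r\to X_{pr}$ is finite. It is flat, and has degree $p$ because it lifts Frobenius. The elements $1,j,\dots,j^{p-1}$ form a basis both of $\hat A$ over $V\hat A$ and of $\Lambda$ over $V\Lambda$. Therefore $p^{-1}\Tr_\varphi$ acts on $q$-expansions as $U$.

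Take $r$ so small that $\epsilon$ and the $g_i$ lie in $\cB=\cO(X_r)$. The operator $u(g)=U(\epsilon g)$ maps $\cB$ boundedly to $\cO(X_{pr})$, and $U(f_0g)=f_0u(g)$. Apply Lemma~\ref{lem:approx} with $\cL=\cO(l\tilde S)$ and $\fd=\lceil h/((p-1)r)\rceil\tilde S$. It shows that $u$ satisfies the hypothesis of Proposition~\ref{prop:fred}, with $\kappa=\#S/((p-1)r)$. The map $g\mapsto f_0g$ to bounded series is continuous. It is injective, since $A\otimes\overline\F_p$ embeds in $\overline\F_p((q))$ and $X_r$ is connected. Its image contains $f$, so the theorem follows from \eqref{eq:quad}.\qed

\section{Overconvergent forms at good primes}\label{sec:good}

We return to the notation of Theorem~\ref{thm:good}, and prove the estimates for a Fredholm determinant $D$. It is identified with \eqref{eq:D} in the next section.

Let $Y(r)$ and $Y'(r)$ be the loci of good reduction on which the Hasse invariant has valuation at most $r$. For $r<1/(p+1)$, division by the canonical subgroup gives a finite \'etale map $\varphi'\colon Y'(r)\to Y'(pr)$ of degree $p$; see \cite[Ch.~3]{Ka} and \cite[Thm.~3.3]{Buz}. We normalise the level structure so that $\varphi'$ reduces to Frobenius. The dual isogeny identifies $\omega$ with $\varphi'^*\omega$, where $\omega$ is the Hodge bundle. It multiplies integral generators by elements of valuation in $[0,1]$, and by units on the ordinary locus.

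\begin{lem}
There is a unique $\varphi\colon Y(r)\to Y(pr)$ which lies over $\varphi'$ and reduces to $F$. It is finite \'etale of degree $p$.
\end{lem}

\begin{proof}
The \'etale map $1\times\pi\colon Y\times Y\to Y\times Y'$ carries the graph of $F$ isomorphically onto the graph of $\pi F$. It therefore identifies the formal completions along these graphs, and hence their tubes. The map $(1,\varphi'\pi)$ sends $Y(r)$ into the second tube, so it lifts uniquely to the first. This defines $\varphi$. The fibres of $\pi$ are identified with their reductions, on which $F$ is bijective. So $\varphi$ is the base change of $\varphi'$ by $\pi$.
\end{proof}

By uniqueness $\varphi$ is defined over $\Q_p$, and $\varphi\gamma=\gamma^F\varphi$ for $\gamma\in G$. Hence the operators $\varphi^*$ and $p^{-1}\Tr_\varphi$ on sections of $\omega^k$ preserve $G$-invariance. On the $p$-adically completed Laurent series at a cusp $z$, the map $\varphi$ is the unique lift of Frobenius with $q\mapsto q^p$. As the width is prime to $p$, it has the form $\varphi^*t_{Fz}=\gamma_zt_z^p$, where $t_z$ is a unit multiple of a root of $q$ and $\gamma_z$ is a constant unit. At $\infty$ our two operators are therefore $V$ and $U$. The same formula shows that both preserve meromorphy on the cuspidal discs, and that $U$ divides a bound for the pole orders at the cusps by $p$.

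On a supersingular disc choose a parameter $z_x$ defined over an unramified extension. The Hasse invariant has simple zeros, so its valuation equals $v(z_x)$ whenever either is less than $1$. For $x\in\Sigma$ put $z_x=u_x-1$, where $u_x$ is the Serre--Tate coordinate. This coordinate is unique up to an exponent in $\Z_p^*$, and for compatible choices $\varphi^*u_{Fx}=u_x^p$ \cite{Ka2}.

Let $Z$ be the cuspidal divisor, and fix $M\ge0$ so that $\cL=\omega^k(MZ)$ has $H^1(X,\cL)=0$. Let $\cB(r,b)$ be the space of $G$-invariant sections of $\cL$ on $X[\rho]$, where $\rho_x=r$ at supersingular points and $\rho_x=b$ on $\Sigma$. If $v(u-1)>b$, then $v(u^p-1)>\min(pb,b+1)$. So for $0<r<1/(p+1)$ we obtain
\begin{equation}\label{eq:improve}
U\colon\cB(r,b)\to\cB\bigl(pr,\min(pb,b+1)\bigr),\qquad\|U\|\le p^{1+|k|}.
\end{equation}
For small $r$ and $b$, the form $f$ has no poles on $X[\rho]$ other than cusps. In particular its coefficients are bounded. Iterating $U$, we find $s_0$ and $r_1>1/(p+1)$ with $U^{s_0}f\in\cB(r_1,1)$.

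Now let $1/(p+2)\le r<1/(p+1)$, and put $D=\det(1-TU\mid\cB(r,1))$. This does not depend on $r$, by \eqref{eq:improve} and the identity $\det(1-Tuu')=\det(1-Tu'u)$ of \cite[\S5]{Se1}. Let $\mathfrak s_0$ and $\mathfrak c$ be the divisors of the points $z_x=0$, for $x$ supersingular and for $x\in\Sigma$ respectively. The divisor $\mathfrak c$ consists of canonical lifts, so it is $G$-stable. The divisor $\mathfrak s=\sum_{\gamma\in G}\gamma\mathfrak s_0$ has $\#G$ points in each supersingular disc, all with $v(z_x)\ge1$. Put
\[
\fd=\Bigl\lceil\frac{h}{(p-1)r\,\#G}\Bigr\rceil\mathfrak s+\lceil h\rceil\mathfrak c,\qquad L_h=H^0(X_{\C_p},\cL(\fd))^G.
\]
Apply Lemma~\ref{lem:approx} and average over $G$. Every element of the unit ball of $\cB(pr,2)$ then lies within $p^{v(\#G)-h}$ of $L_h$ in $\cB(r,1)$.

Let $d=\deg(X\to X/G)$. There are $(p-1)\deg\omega=(p-1)\mu d/12$ supersingular points. The invariant sections of $\cL(\fd)$ form either the zero sheaf or a line bundle on $X_{\C_p}/G$ of degree at most $d^{-1}\deg\cL(\fd)$. Hence
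\[
\dim L_h\le\Bigl(\frac{\mu}{12r}+\nu\Bigr)h+O(1).
\]
Proposition~\ref{prop:fred} and \eqref{eq:quad} now give the estimates of Theorem~\ref{thm:good}, with $\mu/(12r)+\nu$ in place of $\kappa$. All the constants, including the norm of $U^{s_0}f$, are bounded independently of $r$. So we may let $r$ tend to $1/(p+1)$.

\section{Traces of Frobenius}\label{sec:trace}

Fix $n\ge1$, and let $\theta_k\in\Z_p$ be the trace of $U^n$ on $\cB(r,1)$ in weight $k$. It is unchanged if we decrease $r$ and $b$. It is also unchanged if we delete smaller discs from the cuspidal residue discs, because $\gamma U^n$ has zero diagonal on principal parts. Thus $\theta_k$ is the trace on the $G$-invariant Monsky--Washnitzer sections of $\omega^k$ over the ordinary locus of $Y_{\F_p}$ minus $\Sigma$.

We use Monsky's trace formula (\cite{Mon}; see \cite[Appendix]{W2} for coefficients). Let $\varphi$ be an overconvergent lift of Frobenius on a smooth affine curve over a finite field, and let $\mathcal M$ be an overconvergent line bundle with an isomorphism $\mathcal M\to\varphi^*\mathcal M$. The formula says that the trace of $\Tr_\varphi$ on sections of $\mathcal M$, minus its trace on sections of $\mathcal M\otimes\Omega^1$, is the sum of the values of this isomorphism at the fixed points of $\varphi$.

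Apply it to $\mathcal M=\omega^k$ and $\gamma\varphi^n$, on the twist of our curve over $\F_{p^n}$ by $\gamma$, and average over $\gamma\in G$. The fixed points are canonical lifts, where the dual isogeny acts on $\omega$ by $\alpha$. The map $\Tr_\varphi$ is $pU$ on $\omega^k$. On $\omega^k\otimes\Omega^1\cong\omega^{k+2}$ it is $U$, since $\varphi^*(dq/q)=p\,dq/q$. Hence
\[
p^n\theta_k-\theta_{k+2}=\frac1{\#G}\sum_{I_n}\alpha^k .
\]
As all the $\theta_k$ are integral, we can iterate this towards $k=-\infty$, and obtain
\[
\theta_k=-\frac1{\#G}\sum_{I_n}\sum_{i\ge0}p^{ni}\alpha^{k-2-2i}=-\frac1{\#G}\sum_{I_n}\frac{\alpha^k}{\alpha^2-p^n}.
\]
So $D=D^{(k)}$, and Theorem~\ref{thm:good} is proved.

For $k\ge2$, writing $\beta=p^n/\alpha$, we deduce
\[
\frac{D^{(k)}(T)}{D^{(2-k)}(p^{k-1}T)}=\exp\Bigl(\sum_{n\ge1}\frac{T^n}{n\,\#G}\sum_{I_n}\frac{\alpha^{k-1}-\beta^{k-1}}{\alpha-\beta}\Bigr).
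\]
The right side lies in $\Q(T)$, by Grothendieck's trace formula for the $(k-2)$-th symmetric power of the $\ell$-adic Tate module. The reciprocal roots of the denominator on the left have valuation at least $k-1$. So $D^{(k)}_{<k-1}$, and with it $D^{(k)}_{\ge k-1}$, has algebraic coefficients. This completes the proof of Corollary~\ref{cor:KS}.

\section{Sharpness of the congruences}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(i)]
Let $P\in Y(0)$ be a pole of $f$, with reduction $x$, and put $P_i=\varphi^i(P)$. Since $j(x)\ne0,1728$, an element of $G$ that fixes $F^ix$ acts trivially on $Y'$. It is then a deck transformation of $Y\to Y'$ with a fixed point, so it acts trivially on $Y$. Hence each residue disc contains at most one point of the orbit $GP_i$. The disc of $P_s$ contains one exactly when $\nu\mid s-i$.

The poles of $U^if$ on $Y(0)$ are simple and lie at $GP_i$. The valuation of their residues, taken with respect to integral coordinates and generators, is independent of $i$. Indeed $\varphi$ is given by $u\mapsto u^p$, and its derivative cancels the factor $p^{-1}$ in $U$.

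Put $b_i=v(u_x(P)^{p^i}-1)$. As $P$ has no complex multiplication, $u_x(P)$ is not a root of unity. So the $b_i$ are finite and strictly increasing, and $b_i=i+O(1)$.

Fix $s$, and let $u$ be the Serre--Tate coordinate on the disc of $P_s$. Let $\xi$ be an integral generator of $\omega^k$ there, pulled back by $\varphi$ from the disc of $P_{s+1}$. Let $J$ be the set of $0\le i<s$ with $\nu\mid s-i$ and $B_{s-i}\ne0$. For $i\in J$ let $Q_i$ be the point of $GP_i$ in our disc. Put
\[
g=\sum_{i\le s}B_{s-i}U^if,\qquad \Omega=\frac{g-VUg}{\xi}\prod_{i\in J}\bigl(u^p-u(Q_i)^p\bigr)\,du .
\]
The expansion of $g-VUg$ is $\sum_{p\nmid n}([T^s]BR_n)q^{n/m}$, so it has valuation at least $e_s(B,f)$. The special fibre is irreducible, so the same bound holds at its generic point. Hence the sum of the residues of $\Omega$ in the disc has valuation at least $e_s(B,f)$.

The function $VUg/\xi$ depends only on $u^p$. Its term in $\Omega$ is multiplied by a primitive $p$-th root of unity $\zeta_p$ under $u\mapsto\zeta_pu$, so its residues sum to zero. The other term has a single pole, at $P_s$, and $v(u(P_s)^p-u(Q_i)^p)=b_{i+1}$. Therefore
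\[
e_s(B,f)\le\sum_{i\in J}b_{i+1}+O(1).
\]
This is at most $s^2/(2\nu)+O(s)$. If $B$ has degree $r$, then $\#J\le\lfloor r/\nu\rfloor$, which gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(ii)]
We may assume $c>0$. Since $R_{-1}=1$, formula \eqref{eq:R} gives $v(B_s)\ge cs^2-O(1)$. Thus $B$ is entire, and so is $BR_1$.

Let $y=\Delta(2\tau)/\Delta(\tau)$. We use the following results of Buzzard and Calegari \cite{BC}. The operator $U$ is compact on the space of overconvergent cusp forms with orthonormal basis $y_i=(2^6y)^i$, $i\ge1$. It is self-adjoint for the pairing $\langle y_i,y_l\rangle=i\delta_{il}$. Its nonzero eigenvalues $\lambda_i$ are simple, and
\[
v(\lambda_i)=1+2v\bigl((3i)!/i!\bigr)=4i+O(\log 2i).
\]
Finally, $y(\tau/2)$ and $y((\tau+1)/2)$ have sum $48y+2^{12}y^2$ and product $-y$.

The last fact gives $j=(1+2^8y)^3/y=y^{-1}+768+2^{13}Uy$ and $U(y^{-1})=-24-2^{11}y$. So $Uj=744+2^{11}(4U^2-1)y$, and
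\[
R_1(T)=196884+2^{11}T\,a_1\bigl((1-TU)^{-1}(4U^2-1)y\bigr).
\]
An eigenvector $\psi_i$ for $\lambda_i$ is an eigenform of all the Hecke operators, because $\lambda_i$ is simple. So $a_1(\psi_i)\ne0$, and $\langle y,\psi_i\rangle=2^{-12}a_1(\psi_i)\ne0$. Thus $y$ is not in the image of $U-\lambda_i$, and its spectral projection is a nonzero multiple of $\psi_i$. As $4\lambda_i^2\ne1$, the function $R_1$ has a pole at $1/\lambda_i$, where $B$ must vanish. The Newton polygon of $B$ therefore has height at most $2s^2+O(s\log 2s)$ at $s$. By convexity this height is at least $cs^2-O(1)$, so $c\le2$.
\end{proof}

\section{The congruence kernel}

Let $\cG$ be the completion of $\SL_2(\Q)$ for the topology given by the subgroups of finite index in $\SL_2(\Z)$. There is an exact sequence
\[
1\to\cC\to\cG\to\SL_2(\A_f)\to1
\]
with $\cC$ profinite \cite{Se2}. The group $\SL_2(\A_f)$ acts, with open stabilisers, on the classes of irreducible continuous complex representations of $\cC$. We need three classical facts.
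\begin{itemize}
\item[(a)] Every subgroup of finite index in $\SL_2(\Z[1/p])$ is a congruence subgroup (Mennicke and Serre, see \cite{Se2}).
\item[(b)] The group of topological central extensions of $\SL_2(\Q_p)$ by $\R/\Z$ is finite \cite{Moo}.
\item[(c)] A topological central extension of $\SL_2(\A_f)$ by $\R/\Z$ which splits over $\SL_2(\Q)$ is trivial (\cite{Moo}; see also \cite{PR}).
\end{itemize}

\begin{lem}\label{lem:kernel}
An irreducible representation $\rho$ of $\cC$ whose class is fixed by $\SL_2(\Q_p)$ is trivial.
\end{lem}

\begin{proof}
Let $\cE\subset\cG$ be the inverse image of $\SL_2(\Q_p)$, a closed normal subgroup. Let $\cN$ denote an open subgroup of the closure of $\SL_2(\Z)$. Then $\cE\cN\cap\SL_2(\Q)$ has finite index in $\SL_2(\Z[1/p])$. The closure of any congruence subgroup of $\SL_2(\Z)$ contains $\cC$. So (a) implies:
\begin{itemize}
\item[$(*)$] every continuous homomorphism from $\cE\cN$ to a finite group kills $\cC$.
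\end{itemize}
For small $\cN$, the group $\cE\cN$ normalises $\ker\rho$, and acts continuously on the finite group $\cC/\ker\rho$. By $(*)$, $\cC$ acts trivially. So $\rho$ has abelian image, and belongs to the group $\mathcal X$ of $\cE$-invariant continuous characters of $\cC$.

Each $\chi\in\mathcal X$ pushes $\cE$ out to a central extension of $\SL_2(\Q_p)$. Suppose that this extension is trivial. Then $\chi$ extends to a continuous character $\tilde\chi$ of $\cE$. As $\SL_2(\Q_p)$ is perfect, $\tilde\chi$ is unique and of finite order. Choose $\cN$ which fixes $\chi$, and hence $\tilde\chi$, and such that $\tilde\chi$ kills $\cE\cap\cN$. Then $\tilde\chi$ extends to a character of $\cE\cN$ trivial on $\cN$, and $\chi$ is trivial by $(*)$. It follows from (b) that $\mathcal X$ is finite.

The group $\SL_2(\Q)$ acts on $\mathcal X$ and has no proper subgroup of finite index. So each $\chi\in\mathcal X$ is invariant under $\SL_2(\Q)$, and hence under $\cG$. It pushes $\cG$ out to a central extension of $\SL_2(\A_f)$ which splits over $\SL_2(\Q)$. By (c), $\chi$ extends to a continuous character of $\cG$. This character is trivial, because $\SL_2(\Q)$ is dense and perfect.
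\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
The group $\cG$ acts with open stabilisers on the space of all meromorphic forms of weight $k$, and the $\cC$-invariants are the congruence forms. So $f$ has a nonzero $\rho$-isotypic component for some nontrivial irreducible representation $\rho$ of $\cC$.

Let $\rho$ be any such representation. The normal core of $\Gamma$ acts trivially on the span of the $\SL_2(\Z)$-translates of $f$, which is a $\cC$-module. So its closure fixes the class of $\rho$. The core contains $\sm1m01$ and $\sm10m1$, and $p\nmid m$, so its closure in $\SL_2(\A_f)$ contains the factor $\SL_2(\Z_p)$. This is a maximal subgroup of $\SL_2(\Q_p)$. By Lemma~\ref{lem:kernel}, the stabiliser of $\rho$ in $\SL_2(\Q_p)$ is exactly $\SL_2(\Z_p)$.

Conjugation by $\sigma\in\mathrm{GL}_2^+(\Q)$ extends to $\cG$. It follows that every nontrivial representation of $\cC$ occurring in $f|_k\sigma$ has stabiliser $\sigma^{-1}\SL_2(\Z_p)\sigma$. This subgroup determines the homothety class of the lattice $\Z_p^2\sigma$.

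Write $\zeta=\exp(2\pi\sqrt{-1}\,l/m)$ with $l\in\Z$. Then $Uf(\tau)=p^{-1}\sum_{b=0}^{p-1}f((\tau-l+mb)/p)$. So $U^if$ is a combination, with nonzero coefficients, of the forms $f|_k\sm1b0{p^i}$, where $b$ runs through a set of representatives of $\Z/p^i$. As $i$ and $b$ vary, the corresponding lattices are pairwise non-homothetic. Hence no two of these forms have a nontrivial isotypic component of the same type. Each has at least one, so they are linearly independent, and so are the $U^if$.
\end{proof}

\section{Unbounded denominators}\label{sec:den}

Let $f$ be a holomorphic form of weight $k$ on $\Gamma$, and take $\zeta=1$. We need a zero estimate, which comes from the modular Wronskian (compare \cite{Mas}).

\begin{lem}\label{lem:zero}
A nonzero linear combination $g$ of $f,Uf,\dots,U^sf$ vanishes at $\infty$ to order $O(p^{2s})$, with a constant depending only on $\Gamma$ and $k$.
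\end{lem}

\begin{proof}
Let $W$ be spanned by the forms $f|_k\sigma$, where $\sigma$ runs over the integer matrices of determinant $p^i$, $0\le i\le s$. This space is stable under $\SL_2(\Z)$, contains $g$, and has dimension $w=O(p^s)$. Extend $g$ to a basis of $W$, and form its Wronskian with respect to $q\,d/dq$. The result is a nonzero holomorphic form on $\SL_2(\Z)$, with a character, of weight $w(k+w-1)$. Its order in $q$ is at least that of $g$, and at most $w(k+w-1)/12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:den}]
We recall some standard facts. The function $f/\eta^{2k}$ is algebraic over $\overline\Q(j)$. So the $a(n)$ lie in a number field $K$, and by Eisenstein's theorem they are integral at almost all primes. Galois conjugation preserves the ramification over the $j$-line and the orders of poles. Each conjugate of $f$ is therefore a holomorphic form of weight $k$ on a subgroup of finite index, and all conjugates of $a(n)$ are $O(n^k)$. We may scale $f$ so that $a(0)$ is integral.

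Let $p$ be a prime to which Theorems~\ref{thm:all} and \ref{thm:indep} both apply; this excludes finitely many. Fix $h>0$. Let $Q(T)$ be the product of $T-1$ and the reciprocal polynomial of $D_{<h}$. It is monic, of degree $r\ge1$ say. The factor $T-1$ removes the constant term, so by Corollary~\ref{cor:lin}(i) all the coefficients of $U^sQ(U)f$ have valuation at least $hs-O(1)$.

The forms $U^{s+l}f$, $0\le l<2r$, are linearly independent by Theorem~\ref{thm:indep}. By Lemma~\ref{lem:zero} there are nonnegative integers $n_0,\dots,n_{2r-1}=O(p^{2s})$ with
\[
\Theta_s=\det\bigl(a(n_ip^{s+l})\bigr)_{0\le i,l<2r}\ne0 .
\]
Column operations replace the last $r$ columns by coefficients of $U^{s+l}Q(U)f$, $0\le l<r$. Hence $v(\Theta_s)\ge rhs-O(1)$.

For large $s$, every index occurring in $\Theta_s$ is divisible by $p^s$ and is at most $p^{4s}$. So with $d=d_p(p^{4s})$, the number $d^{2r}\Theta_s$ is a nonzero algebraic integer, whose conjugates are $O((dp^{4ks})^{2r})$. Its norm is a nonzero rational integer of valuation at least $v(\Theta_s)$. Therefore
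\[
rhs\le2r[K:\Q]\,(\log_pd+4ks)+O(1),
\]
and so
\[
\liminf_{s\to\infty}\frac{\log_pd_p(p^{4s})}{s}\ge\frac h{2[K:\Q]}-4k .
\]
Since $h$ is arbitrary and $d_p$ is nondecreasing, the theorem follows.
\end{proof}

The last inequality is empty for $h=k-1$. It is here that congruences of order higher than \eqref{eq:KS} are needed.

\end{document}
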